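\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\mm}{\mathbf{m}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Critical absolutely continuous spectrum]{Analytic two-frequency Schr\"odinger operators and critical absolutely continuous spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
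For an analytic Schr\"odinger operator with one irrational frequency, almost every energy with zero Lyapunov exponent is analytically reducible to rotations, and hence subcritical. This theorem of Avila--Krikorian and Avila--Fayad--Krikorian underlies the recovery of the absolutely continuous spectrum from rational approximants. We show that it is false for two frequencies, even under an arithmetic condition much stronger than Brjuno's. There are arbitrarily small entire potentials for which all but an arbitrarily small part of the spectrum is both absolutely continuous and critical. These energies carry no Bloch waves, and they are missed by the intersection spectra of a sequence of very strong rational approximants. For random analytic potentials, an arbitrarily small change of a Diophantine frequency turns nearly all of the reducible spectrum into spectrum of this kind.
\end{abstract}

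\maketitle

\section{Introduction}

Write $\T=\R/\Z$. Given a real analytic $v:\T^d\to\R$, a phase $\theta\in\T^d$, and a frequency $\alpha\in\T^d$ with $1,\alpha_1,\dots,\alpha_d$ rationally independent, we study the operator on $\ell^2(\Z)$,
\begin{equation}
(H_{\alpha,\theta}\psi)_n=\psi_{n-1}+\psi_{n+1}+v(\theta+n\alpha)\psi_n .
\end{equation}
Its transfer matrices at the energy $E$ are
\[
A(\theta)=\begin{pmatrix}E-v(\theta)&-1\\1&0\end{pmatrix},\qquad A_n(\theta)=A(\theta+(n-1)\alpha)\cdots A(\theta),
\]
and for small $y\in\R^d$ its complexified Lyapunov exponent is
\[
L(E,y)=\lim_{n\to\infty}\frac1n\int_{\T^d}\log\norm{A_n(\theta+iy)}\,\ud\theta .
\]
By Kotani theory \cite{K,S}, the absolutely continuous (ac) spectrum $\Sigma_{\rm ac}$ is the essential closure of $\{E:L(E,0)=0\}$. Following Avila \cite{A1}, an energy with $L(E,0)=0$ is \emph{subcritical} if $L(E,y)=0$ for all small $y$, and \emph{critical} otherwise. It is \emph{reducible to rotations} if $B(\theta+\alpha)^{-1}A(\theta)B(\theta)\in SO(2)$ for some $B:\T^d\to SL(2,\R)$. If $B$ is analytic, then $E$ is subcritical. A \emph{Bloch wave} is a nonzero measurable $u:\T^d\to\C^2$ with $A(\theta)u(\theta)=zu(\theta+\alpha)$ a.e., for some $z\in\C$.

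For $d=1$, the theory of the ac spectrum rests on the following theorem. It was proved by Avila and Krikorian \cite{AK} for almost every frequency, and by Avila, Fayad and Krikorian \cite{AFK} for every irrational one:
\begin{equation}\label{eq_afk}
\text{\emph{almost every $E$ with $L(E,0)=0$ is analytically reducible to rotations.}}
\end{equation}
Thus the critical energies have measure zero and support no ac spectrum. Unless $\alpha$ is exponentially Liouville, almost every $E$ with $L(E,0)=0$ has analytic Bloch waves. Moreover, a typical potential has no critical energies at all \cite{A1}.

Jitomirskaya and Marx \cite{JM} used \eqref{eq_afk} to compare $H_{\alpha,\theta}$ with periodic operators. For a rational frequency let
\[
S_-(p/q)=\bigcap_{\theta}\sigma(H_{p/q,\theta})
\]
be the intersection spectrum. They showed that $S_-(p_n/q_n)$ converges to $\Sigma_{\rm ac}$ up to null sets, which proved a conjecture of Last. For non-Diophantine $\alpha$, their sequence consists of the strong approximants of $\alpha$.

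One would like to have such a theory for several frequencies. Some arithmetic condition is to be expected, and the natural candidates are those under which analytic KAM theory works, such as Brjuno's. We show that \eqref{eq_afk} and its consequences break down for $d=2$, for frequencies with
\begin{equation}\label{eq_arith}
\log\frac1{\norm{k\cdot\alpha}_\T}\le\exp\big(16\sqrt{\log|k|}\,\big)\qquad\text{for all large }k\in\Z^2 .
\end{equation}
Here $\norm{\cdot}_\T$ is the distance to $\Z$. The right side is $|k|^{o(1)}$, whereas the bound $|k|/\log^2|k|$ would already imply Brjuno's condition.

\begin{theorem}\label{thm_main}
For every $\epsilon>0$ there are $\alpha\in\T^2$ satisfying \eqref{eq_arith}, rational vectors $p_j/q_j\to\alpha$ with $|\alpha-p_j/q_j|\le q_j^{-(\log q_j)/8}$, an entire potential $v$ with $\max_{\T^2}|v|<\epsilon$, and a Borel set $\mathcal C\subset\R$ with $|\mathcal C|>4-\epsilon$, such that for every $E\in\mathcal C$:
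\begin{itemize}
\item[(i)] $E$ is $C^\infty$-reducible to rotations, so that $L(E,0)=0$;
\item[(ii)] $E$ is critical, so that it is not analytically reducible to rotations;
\item[(iii)] there is no Bloch wave at $E$;
\item[(iv)] $E\notin S_-(p_j/q_j)$ for all $j$.
\end{itemize}
\end{theorem}

The spectrum has measure at most $4+2\epsilon$, so $\mathcal C$ is nearly all of it. By (i), all solutions are bounded for $E\in\mathcal C$. Subordinacy theory \cite{GP} then shows that the spectrum is purely ac on $\mathcal C$ for every phase, and that $\mathcal C\subset\Sigma_{\rm ac}$ up to a null set.

The potential need be neither small nor finely tuned. Let $(\tau_k)_{k\in\Z^2}$ be the real Fourier basis: $\tau_0=1$, and for each pair $\pm k\neq0$ one of $\tau_{\pm k}$ is $\cos2\pi k\cdot\theta$ and the other is $\sin2\pi k\cdot\theta$. Call a probability measure $\mu$ \emph{admissible} if it is the law of
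\begin{equation}\label{eq_random}
v=v_0+\sum_kt_k\tau_k ,
\end{equation}
where $v_0$ is real analytic, the $t_k$ are independent and uniform on $[-a_k,a_k]$, all $a_k$ are positive, and $\exp(-|k|^{9/8})\le a_k\le\exp(-c|k|)$ for some $c>0$ and all large $k$. Let $\mm$ be the product of Lebesgue measure in $E$ with $\mu$.

\begin{theorem}\label{thm_general}
Let $\alpha_0\in\T^2$ be Diophantine and let $\mu$ be admissible. Let $\mathcal R$ be the set of $(E,v)$ for which $A$ is analytically conjugate to a constant rotation at the frequency $\alpha_0$. For every $\epsilon>0$ there are $\alpha$ and $p_j/q_j$ as in Theorem \ref{thm_main}, with $|\alpha-\alpha_0|<\epsilon$, such that {\rm(i)--(iv)} hold at the frequency $\alpha$ for all $(E,v)\in\mathcal R$ outside a set of $\mm$-measure less than $\epsilon$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item In the proof of Theorem \ref{thm_main}, a single $\alpha$ works with probability greater than $1-\epsilon$ for an admissible $\mu$. Product measures of this kind define ``typical'' in \cite{A1}. So Avila's theorem on the typical absence of critical energies also fails for two frequencies.
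\item The criticality is of a kind that does not occur for $d=1$, where quantization of the acceleration \cite{A1} forces $L(E,y)\ge2\pi|y|$ at critical energies. On $\mathcal C$ we have $L(E,y)=o(|y|)$; see Remark \ref{rem_final}.
\item By (iii), $A$ is not even measurably conjugate to a constant.
\item Adding typical frequencies on which $v$ does not depend gives counterexamples to \eqref{eq_afk}, with \eqref{eq_arith}, for every $d\ge2$.
\item We do not decide whether \eqref{eq_afk} holds for Diophantine $\alpha$ when $d\ge2$. Also, (iv) concerns the strong approximants. Almost every point of $\mathcal C$ is recovered along a different sequence of rationals; see Remark \ref{rem_final}.
\end{enumerate}
\end{remark}

The mechanism is a chain of resonances, each of which makes the next one effective. Suppose that $A$ is close to a rotation by $\rho+\Phi(l\cdot\theta)$, where $\norm{l\cdot\alpha}_\T$ is much smaller than $\Phi$. The angle is then slowly modulated, and it sweeps across many tiny spectral gaps. These gaps are too small to destroy the ac spectrum. However, crossing them creates Fourier modes of very high order near the line $\R l$, far larger than analyticity in a fixed strip would allow. We place the next resonance $l'$ among these modes. Since the coefficient at $l'$ is only subexponentially small, a subexponentially small divisor suffices to repeat the process. The main task is to bound that coefficient from below. We do so by computing its second variation in $v$.

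Section \ref{sec_prelim} fixes notation, and Sec.~\ref{sec_freq} constructs the frequency. The induction is set up in Sec.~\ref{sec_outline}. Its upper bounds are proved in Sec.~\ref{sec_kam}, its lower bound in Sec.~\ref{sec_second}, and the two are combined in Sec.~\ref{sec_step}. The theorems are deduced in Sec.~\ref{sec_proof}, with the help of two appendices.

\subsection{Further remarks on earlier work}
Analytic reducibility near constants, for any $d$, goes back to Dinaburg--Sinai \cite{DS} and Eliasson \cite{E}. For Brjuno-type conditions see R\"ussmann \cite{R} and Chavaudret--Marmi \cite{CM}. The smallness required there depends on $\alpha$, so there is no conflict with Theorem \ref{thm_main}. For $d=1$, Jitomirskaya, Li and Shao \cite{JLS} recently extended \cite{JM} by proving that $S_-$ is continuous in measure at every frequency, again using \eqref{eq_afk}.

Several differences between one and two frequencies were known. Bourgain \cite{B1} found point spectrum at arbitrarily small coupling. Avila and Jitomirskaya announced super-Liouville frequencies for which typical analytic potentials have no ac spectrum; see the account in \cite{HWZ}. Duarte and Klein \cite{DK} found topological obstructions to domination. None of these contradicts \eqref{eq_afk}. The closest work is that of Hou, Wang and Zhou \cite{HWZ}, who proved perturbative $C^\infty$-reducibility to rotations for certain Liouville frequency vectors. Theorem \ref{thm_main} shows that, with two frequencies, a loss of analyticity can really occur.

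Several tools are borrowed. Lemma \ref{lem_kam} is a version of the elimination of non-resonant terms of Hou and You \cite{HY}. Lemma \ref{lem_rot} is a familiar monotonicity argument; compare \cite[Sec.~3]{JLS}. Building a vector from a chain of rational lines goes back to Khintchine \cite{Kh}. Slow modulations were used by Avila \cite{A2} to construct unusual ac spectrum over other base dynamics. Appendix \ref{app_growth} uses the method of Goldstein--Schlag \cite{GS1} and Bourgain \cite{B2}.

\section{Preliminaries}\label{sec_prelim}

From now on $d=2$. Put $e(x)=\exp(2\pi ix)$, $e_k(\theta)=e(k\cdot\theta)$ and $|k|=|k_1|+|k_2|$. For $u$ holomorphic on the strip $|\im\theta_1|,|\im\theta_2|<h$, let $\norm u_h$ be its supremum norm there, and let $\norm u_0$ be the supremum on $\T^2$. We write $u^*(\theta)=\overline{u(\bar\theta)}$ and $u^+=u(\cdot+\alpha)$. The truncation $\Pi_N$ to the modes $|k|\le N$, $N\ge1$, satisfies
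\begin{equation}\label{eq_tail}
\norm{(1-\Pi_N)u}_{h/2}\le Ch^{-2}\exp(-hN)\norm u_h\qquad(0<h\le1).
\end{equation}
It keeps at most $5N^2$ terms, each of norm at most $\norm u_h$.

Let $\mathsf R_\rho$ be the rotation by $2\pi\rho$ and $D_\rho=\operatorname{diag}(e(\rho),e(-\rho))$. The unitary matrix $Z=2^{-1/2}\left(\begin{smallmatrix}1&1\\-i&i\end{smallmatrix}\right)$ satisfies $Z^{-1}\mathsf R_\rho Z=D_\rho$. A \emph{frame} is a function $W=BZ$, where $B:\T^2\to SL(2,\R)$ is analytic and null-homotopic. We put
\[
A[W]=(W^+)^{-1}AW,
\]
which is $SU(1,1)$-valued on $\T^2$. We have $\det W=i$ and $\norm{W^{-1}}=\norm W$. The first row of $W$ has the form $(f,f^*)$, with $|f|\ge1/(\sqrt2\norm W)$ on $\T^2$.

Replacing $v$ by $v+w$ multiplies $A$ on the right by $\left(\begin{smallmatrix}1&0\\w&1\end{smallmatrix}\right)$. Hence it multiplies $A[W]$ on the right by
\begin{equation}\label{eq_Y}
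I+wY_f,\qquad Y_f=i\begin{pmatrix}ff^*&f^{*2}\\-f^2&-ff^*\end{pmatrix}.
\end{equation}

Let $\rot=\rot(E,v)\in[0,\frac12]$ be the fibered rotation number \cite{H}. It is continuous, non-increasing in $E$, and invariant modulo $1$ under null-homotopic conjugacies.

\begin{lemma}\label{lem_rot}
Fix $v$, $b\ge1$ and $0\le\varepsilon\le1$. Let $\mathcal E$ be the set of $E$ for which there are a frame $W$ and $\rho\in\T$ with $\norm W_0\le b$ and $\norm{A[W]-D_\rho}_0\le\varepsilon$. Then $\norm{\rot-\rho}_\T\le C\varepsilon$. For every interval $I$, the set $\{E\in\mathcal E:\rot(E)\in I\}$ has diameter at most $C(|I|+\varepsilon)$. Here $C=C(b)$.
\end{lemma}

\begin{proof}
The first claim follows from the definition of the rotation number. Let $E,E+t\in\mathcal E$ with $t>0$. Then $\norm A_0\le2b^2$ at both energies, so $t\le4b^2$. Raising the energy by $t$ multiplies $A$ on the right by $\left(\begin{smallmatrix}1&0\\-t&1\end{smallmatrix}\right)$. This shear turns a unit vector $(x_1,x_2)$ clockwise by at least $ctx_1^2$. Since $A$ maps the vertical line to the horizontal line, the lift of the two-step action on directions decreases everywhere by at least $ct$. The same holds after conjugating by $B$, with a smaller $c$. In those coordinates the two-step lift at $E$ is within $C\varepsilon$ of the translation by $2\rot(E)$. Hence $\rot(E+t)\le\rot(E)-ct+C\varepsilon$.
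\end{proof}

\section{Construction of the frequency}\label{sec_freq}

Let $X_0$ be a large integer, and define for $j\ge0$
\[
X_{j+1}=\exp(X_j^4),\qquad Q_j=\exp\big((\log X_j)^2\big),\qquad\lambda_{j+1}=\exp(-X_j^3).
\]
At stage $j$, the symbol $o(1)$ denotes a quantity that tends to $0$ as $X_j\to\infty$. It is therefore small for all $j$ once $X_0$ is large. For $j\ge1$,
\begin{equation}\label{eq_scales}
Q_{j-1}=X_j^{o(1)},\qquad\lambda_j^{-1}=X_j^{o(1)},\qquad X_j=Q_j^{o(1)},\qquad\log Q_j=Q_{j-1}^{o(1)}.
\end{equation}
In particular, $\exp(-Q_{j-1})$ and $\exp(-X_j^{1/2})$ are smaller than any fixed power of $1/Q_j$. We use these facts without further comment.

\begin{prop}\label{prop_freq}
Let $\alpha_0\in\R^2$ and let $X_0$ be large. There are $\alpha$ satisfying \eqref{eq_arith}, with $|\alpha-\alpha_0|\le C/X_0$, and primitive vectors $l_j\in\Z^2$, with $|l_1|=X_0$, such that for all $j\ge1$:
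\begin{itemize}
\item[(a)] $l_{j+1}=J_jl_j+r_j$, where $Q_j^{1/4}\le J_j\le2Q_j^{1/4}$, $|r_j|\le X_j$ and $r_j\notin\Z l_j$. Hence $Q_j^{1/4}\le|l_{j+1}|\le Q_j^{1/3}$.
\item[(b)] $l_j\cdot\alpha\equiv\omega_j\pmod 1$, where $1/Q_j\le\omega_j\le4/Q_j$.
\item[(c)] $\norm{k\cdot\alpha}_\T\ge\frac12Q_{j-1}^{-2}|k|^{-3}$ if $k\notin\Z l_j$ and $|k|\le X_j^{1/10}$.
\item[(d)] There is a rational vector $p_j/q_j$, of order $q_j$ in $\T^2$, with $l_j\cdot p_j/q_j\in\Z$, $X_j^{1/5}\le q_j\le X_j^2$ and $|\alpha-p_j/q_j|\le Q_j^{-1/2}\le q_j^{-(\log q_j)/8}$.
\item[(e)] Every arc of length $X_j^{-1/10}$ in $\T$ contains a point $k\cdot\alpha$ with $|k|\le X_j$.
\end{itemize}
\end{prop}

\begin{proof}
We construct $l_j$ together with $\beta_j\in\R^2$ such that
\begin{equation}\label{eq_beta}
l_j\cdot\beta_j\in\Z,\qquad\norm{k\cdot\beta_j}_\T\ge Q_{j-1}^{-2}|k|^{-3}\quad\text{for }k\notin\Z l_j .
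\end{equation}
Let $l^\perp$ be $l$ rotated by a right angle. If $l_j\cdot\beta\in\Z$ and $I$ is an interval with $Q_{j-1}^{-3/2}\le|I|\le1$, then some point of $\beta+Il_j^\perp$ satisfies \eqref{eq_beta}. Indeed, $k\cdot l_j^\perp$ is a nonzero integer for $k\notin\Z l_j$, so $k$ excludes a subset of $I$ of measure at most $2Q_{j-1}^{-2}|k|^{-3}$. For $l_1=(X_0-1,1)$, this gives $\beta_1$ within $C/X_0$ of $\alpha_0$.

Given $l_j$ and $\beta_j$, Dirichlet's theorem gives $r_j=(n,0)$ with $1\le n\le X_j$ and $\norm{r_j\cdot\beta_j}_\T\le1/X_j$. Since $l_j$ is primitive and $|l_j|>1$, the integer $\Delta=|r_j\cdot l_j^\perp|$ is nonzero, and $\Delta\le X_j^2$. Move $\beta_j$ in the direction $l_j^\perp$, by at most $|l_j|/X_j$, to a point $\beta$ with $r_j\cdot\beta\in\Z$. Then $\Delta\beta\in\Z^2$, and we put $p_j/q_j=\beta$. The denominator $q'$ of the first coordinate of $\beta$ divides both $n$ and $q_j$. Applying \eqref{eq_beta} to $k=(q',0)$ gives $Q_{j-1}^{-2}q'^{-3}\le q'|l_j|/X_j$. So $X_j^{1/5}\le q'\le X_j$.

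In a basis of $\Z^2$ whose first vector is $l_j$, we have $r_j=(a,\pm\Delta)$. Choose $J_j\equiv1-a\pmod\Delta$ in the range stated in (a). Then $l_{j+1}=J_jl_j+r_j$ is primitive and $l_{j+1}\cdot\beta\in\Z$. The condition $t\,l_j\cdot l_{j+1}^\perp\in[2/Q_j,3/Q_j]$ defines an interval of $t$ of length $1/(\Delta Q_j)\ge Q_j^{-3/2}$. Choose $t$ in it so that $\beta_{j+1}=\beta+tl_{j+1}^\perp$ satisfies \eqref{eq_beta}. Then $|\beta_{j+1}-\beta|\le3Q_j^{-2/3}$.

The limit $\alpha=\lim\beta_j$ satisfies $|\alpha-\beta_j|\le X_j^{-1/2}$, and (a)--(d) follow. The points $m\alpha_1$, $0\le m<q'$, lie within $X_jQ_j^{-1/2}$ of a full grid of mesh $1/q'$. This gives (e).

Finally, let $X_{j-1}^{1/10}<|k|\le X_j^{1/10}$ with $j\ge2$. If $k\notin\Z l_j$, then (c) bounds the left side of \eqref{eq_arith} by $C\log^2|k|$. If $k\in\Z l_j$, then $|k|\ge Q_{j-1}^{1/4}$, and (b) bounds it by
\[
\log Q_j=\exp\big(8\sqrt{\log Q_{j-1}}\big)\le\exp\big(16\sqrt{\log|k|}\big).\qedhere
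\]
\end{proof}

\section{Outline of the argument -- a chain of resonances}\label{sec_outline}

Fix $b\ge2$ and an admissible $\mu$ for which the series \eqref{eq_random} converges uniformly in $\norm\cdot_{1/b}$. Let $\alpha$ be given by Proposition \ref{prop_freq}. We assume that
\begin{equation}\label{eq_ak}
a_k\ge s_j:=\exp(-X_j^{5/2})\qquad\text{for }|k|\le X_j^2,\ j\ge0 .
\end{equation}
For a given $\mu$ this holds once $X_0$ is large. In Sections \ref{sec_outline}--\ref{sec_step}, the constants $c,C$ and all other lower bounds on $X_0$ depend only on $b$.

\begin{definition}
A \emph{normal form of level $0$} for $(E,v)$ consists of a frame $W$ and $\rho\in\T$ with
\[
\norm W_{1/b}\le b,\qquad\norm{A[W]-D_\rho}_{1/b}\le Q_0^{-200}.
\]
For $j\ge1$ let $h_j=Q_{j-1}^{-3}$. A \emph{normal form of level $j$} consists of a frame $W$, $\rho\in\T$, and a real trigonometric polynomial $\Phi$ on $\T$, of mean zero and degree at most $Q_{j-1}^5$, with
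\[
\norm W_{h_j}\le(2-2^{-j})b,\quad\norm{\Phi(l_j\cdot\theta)}_{h_j}\le Q_{j-1}^{-100},\quad\norm{A[W]-D_{\rho+\Phi(l_j\cdot\theta)}}_{h_j}\le\exp(-Q_{j-1}).
\]
It is \emph{modulated} if $|\Phi'|\ge\lambda_j$ outside a set of measure at most $1/X_{j-1}$.
\end{definition}

By the inequalities of Cauchy and Bernstein, a modulated normal form satisfies
\begin{equation}\label{eq_osc}
|\Phi''|\le1,\qquad\osc\Phi\ge\lambda_j/(2\pi Q_{j-1}^5)=X_j^{-o(1)}.
\end{equation}

One can remove $\Phi$ at the cost of a much narrower strip. Let $\Psi$ be the real trigonometric polynomial of mean zero with $\Psi(x+\omega_j)-\Psi(x)=\Phi(x)$. Then $\norm{\Psi(l_j\cdot\theta)}_{h_j}\le Q_j$. By Cauchy's estimate, $|\im\Psi(l_j\cdot\theta)|\le1/Q_j$ on the strip of width $2h_{j+1}$. So the frame $W^\flat=WD_{\Psi(l_j\cdot\theta)}$ satisfies
\begin{equation}\label{eq_flat}
\norm{W^\flat}_{2h_{j+1}}\le(1+C/Q_j)\norm W_{h_j},\qquad\norm{A[W^\flat]-D_\rho}_{2h_{j+1}}\le2\exp(-Q_{j-1})\le Q_j^{-200}.
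\end{equation}
At level $0$ we put $W^\flat=W$.

For $j\ge0$ define the non-resonant set
\[
\mathcal N_j=\big\{(E,v):\ \norm{m\rot+k\cdot\alpha}_\T\ge3Q_j^{-18}\ \text{ for }m=2,4\text{ and }|k|\le Q_j^5\big\}.
\]
Let $G_0$ be the set of $(E,v)$, $v\in\operatorname{supp}\mu$, that have a normal form of level $0$. Let $G_{j+1}$ be the set of points of $G_j\cap\mathcal N_j$ that have a modulated normal form of level $j+1$. These sets are closed, by Montel's theorem.

\begin{prop}\label{prop_step}
For all $j\ge0$ we have $\mm(G_j\setminus G_{j+1})\le C/X_j$.
\end{prop}

\begin{prop}\label{prop_limit}
Every point of $G_\infty=\bigcap_jG_j$ satisfies {\rm(i)--(iii)} of Theorem \ref{thm_main}, and $\mm$-almost every point of it satisfies {\rm(iv)}.
\end{prop}

Given these two propositions, it remains only to check that $G_0$ is large.

\section{Elimination of non-resonant modes}\label{sec_kam}

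Let $0<h,\gamma\le1$, $N\ge1$, $l\in\Z^2\setminus\{0\}$ and $\rho\in\T$. Assume that for $|k|\le N$,
\begin{equation}\label{eq_nonres}
\norm{2\rho+k\cdot\alpha}_\T\ge\gamma,\qquad\text{and}\qquad\norm{k\cdot\alpha}_\T\ge\gamma\ \text{ unless }k\in\Z l .
\end{equation}
Put
\[
\mathcal Lu=u-e(2\rho)u^+,\qquad S=\mathcal L^{-1}\Pi_N,\qquad K=5N^2/\gamma,\qquad\eta=h^{-2}\exp(-hN).
\]
The operator $S$ has norm at most $K$ for each of the norms $\norm\cdot_{h'}$, $h'\ge0$.

\begin{lemma}\label{lem_kam}
There is a holomorphic map $P\mapsto\chi(P)$, from the complex matrix functions $P=(p_{mn})$ with $\norm P_h<1/(20K)$ to scalar functions, with $\norm{\chi(P)}_h\le\norm P_h$ and
\begin{equation}\label{eq_taylor}
2\pi i\,\chi(P)=p_{11}-\tfrac12p_{11}^2-p_{12}Sp_{21}+(\text{terms of order}\ge3),
\end{equation}
which has the following property. Suppose that $D_\rho(I+P)$ is $SU(1,1)$-valued on $\T^2$. Then there are a null-homotopic analytic $U:\T^2\to SU(1,1)$, a number $\rho'\in\T$, and a real trigonometric polynomial $\Phi(x)=\sum_{0<|ml|\le N}\hat\Phi(m)e(mx)$ depending continuously on $P$, such that
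\begin{gather*}
\norm{U-I}_h\le CK\norm P_h,\qquad\norm{\Phi(l\cdot\theta)}_h\le K\norm P_h,\\
\norm{(U^+)^{-1}D_\rho(I+P)U-D_{\rho'+\Phi(l\cdot\theta)}}_{h/2}\le C\eta,
\end{gather*}
and
\begin{equation}\label{eq_coeff}
|\hat\Phi(m)-\widehat{\chi(P)}(ml)|\le C\big(\eta+\norm{ml\cdot\alpha}_\T\big)\qquad(0<|ml|\le N).
\end{equation}
\end{lemma}

\begin{proof}
The line spanned by $(1,\zeta)^T$ is invariant under $D_\rho(I+P)$ exactly when
\[
\mathcal L\zeta=\mathcal F(\zeta):=-p_{21}-p_{22}\zeta+e(2\rho)(p_{11}+p_{12}\zeta)\zeta^+ .
\]
On the ball $\norm\zeta_h\le\frac12$, both the size and the Lipschitz constant of $S\mathcal F$ are at most $3K\norm P_h$. So $S\mathcal F$ has a fixed point $\zeta$, holomorphic in $P$, with $\norm\zeta_h\le3K\norm P_h$. To first order $\zeta=-Sp_{21}$. Define $2\pi i\chi=\log(1+p_{11}+p_{12}\zeta)$. This gives \eqref{eq_taylor} and the bound on $\chi$.

Since $\mathcal L\zeta=\Pi_N\mathcal F(\zeta)$, the estimate \eqref{eq_tail} gives, on the strip of width $h/2$,
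\[
D_\rho(I+P)(1,\zeta)^T=e(\rho+\chi)(1,\zeta^+)^T+O(\eta).
\]
In the $SU(1,1)$ case put
\[
\nu=(1-\zeta\zeta^*)^{1/2},\quad U_1=\frac1\nu\begin{pmatrix}1&\zeta^*\\\zeta&1\end{pmatrix},\quad\varphi=\frac{\chi+\chi^*}2,\quad\xi=\pi i(\chi-\chi^*)+\log\nu^+-\log\nu .
\]
The first column of $(U_1^+)^{-1}D_\rho(I+P)U_1$ is $(e(\rho+\varphi)\exp\xi,\,0)^T+O(\eta)$. The second column is determined by the $SU(1,1)$ symmetry, and $\xi^*=\xi$. As the determinant is $1$ and $\xi$ is small, $\xi=O(\eta)$. So this matrix equals $D_{\rho+\varphi}+O(\eta)$. Taking Fourier coefficients of $\xi$ also gives $|\hat\varphi(k)-\hat\chi(k)|\le C(\eta+\norm{k\cdot\alpha}_\T)$.

By \eqref{eq_nonres} we can write $\Pi_N\varphi=\hat\varphi(0)+\Phi(l\cdot\theta)+\psi^+-\psi$, where $\hat\Phi(m)=\hat\varphi(ml)$ and $\psi$ is real with $\norm\psi_h\le K\norm P_h$. Take $U=U_1D_\psi$ and $\rho'=\rho+\hat\varphi(0)$, and apply \eqref{eq_tail} to $\varphi$.
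\end{proof}

To pass from level $j$ to level $j+1$, we apply the lemma to $A[W^\flat]$ with
\begin{equation}\label{eq_param}
h=2h_{j+1},\qquad N=Q_j^5,\qquad\gamma=Q_j^{-18},\qquad l=l_{j+1}.
\end{equation}
Then $K\le Q_j^{29}$ and $C\eta\le\exp(-Q_j)$. For points of $\mathcal N_j$, condition \eqref{eq_nonres} follows from Lemma \ref{lem_rot} and Proposition \ref{prop_freq}(c). Whenever $\norm P_h\le2Q_j^{-200}$, the resulting triple $(W^\flat U,\rho',\Phi)$ is a normal form of level $j+1$.

To see whether it is modulated, we use the functionals
\[
\Lambda_x(u)=\sum_{0<|ml_{j+1}|\le N}2\pi im\,\hat u(ml_{j+1})e(mx),\qquad|\Lambda_x(u)|\le Q_j^{11}\norm u_0\qquad(x\in\T).
\]
Since $\omega_{j+1}\le4\exp(-X_j^8)$, the estimate \eqref{eq_coeff} shows that the new $\Phi$ satisfies
\begin{equation}\label{eq_Phiprime}
|\Phi'(x)-\Lambda_x(\chi(P))|\le\lambda_{j+1}.
\end{equation}

\section{The second variation -- how one resonance feeds the next}\label{sec_second}

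Let $j\ge1$. Fix a point of $G_j\cap\mathcal N_j$ and a modulated normal form $(W,\rho,\Phi)$ of level $j$ for it. This point also lies in $\mathcal N_{j-1}$. We drop the index $j$ from $Q,X,l,J,\omega,h$, and write $R=Q_{j-1}$ and $l'=l_{j+1}$. Thus $h=R^{-3}$. The operators $\mathcal L$ and $S$ are those given by \eqref{eq_param}. A function on $\T$ is also regarded as a function on $\T^2$, through the variable $l\cdot\theta$.

Let $f$ be the upper left entry of $W$. That of $W^\flat$ is $F=fe(\Psi)$. By \eqref{eq_Y} and \eqref{eq_taylor}, the second derivative of $w\mapsto\chi(wY_F)$ at $w=0$ is $-(2\pi i)^{-1}\mathcal H$, where
\begin{equation}\label{eq_H}
\mathcal H(w,w')=w'F^{*2}S(wF^2)+wF^{*2}S(w'F^2)-ww'(FF^*)^2 .
\end{equation}
The next proposition is the heart of the proof. It says that modes of the potential of order at most $X^2$ act on the far higher mode $l'$ with only a polynomial loss.

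\begin{prop}\label{prop_hess}
For every $x\in\T$ there are $\nu,\nu'\in\Z^2$ with $|\nu|,|\nu'|\le X^2$ and
\[
|\Lambda_x(\mathcal H(\tau_\nu,\tau_{\nu'}))|\ge X^{-11}.
\]
\end{prop}

For $|k|\le X$, define a function $g_k$ on $\T$ by
\[
S\big(e_k\,e(2\Psi)\big)=e_k\,e(2\Psi)\,g_k .
\]
Then $|g_k|\le Q^{29}$. Let $\sigma_k\in[-\frac12,\frac12)$ represent $2\rho+k\cdot\alpha$. Apply $\mathcal L$ to the definition, and use \eqref{eq_tail} on the strip of width $2h_{j+1}$ to drop $\Pi_N$. This gives
\begin{equation}\label{eq_g}
g_k(t)-e\big(\sigma_k+2\Phi(t)\big)g_k(t+\omega)=1+O(\exp(-Q))\qquad(t\in\T).
\end{equation}
The zeros of $\sigma_k+2\Phi$ are the places where the energy crosses the gap associated with $k$. We show that a crossing forces high frequencies into $g_k$.

\begin{lemma}\label{lem_cross}
There are $k\in\Z^2$ and $n\in\Z$ with $|k|\le X$, $|\sigma_k|\le2R^{-100}$, $\big||n|-J\big|\le X$ and $|\hat g_k(n)|\ge X^{-2}$.
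\end{lemma}

\begin{proof}
Suppose not. Consider any $k$ with $|k|\le X$ such that $\sigma_k$ lies in the range of $-2\Phi$. Put $\kappa=e(\sigma_k+2\Phi)$ and $\mathcal Mg=g-\kappa\,g(\cdot+\omega)$. Note that $|\hat\kappa(m)|\le2\exp(-h|m|)$.

Split $g_k=g+g_{\rm mid}+g_{\rm hi}$ into the modes with $|n|<J-X$, with $\big||n|-J\big|\le X$, and with $|n|>J+X$. If $\Pi$ is the truncation to $|n|\le J$, then
\[
\mathcal Mg=\Pi\mathcal Mg_k-\Pi\mathcal Mg_{\rm mid}-\Pi\mathcal Mg_{\rm hi}+(1-\Pi)\mathcal Mg .
\]
We estimate the terms on the right by summing their Fourier coefficients. The first is $1+o(1)$ by \eqref{eq_g}. The second is $O(R^3/X)$ by our assumption. The last two involve only $\hat\kappa(m)$ with $|m|>X$, so they are $O(JQ^{29}h^{-1}\exp(-hX))$. Hence $|\mathcal Mg-1|\le\frac12$ on $\T$.

Let $M=\max|g|$. Bernstein's inequality gives $|g'|\le2\pi JM$, and therefore
\[
|(1-\kappa)g-1|\le\tfrac12+2\pi J\omega M .
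\]
Evaluating at a zero of $1-\kappa$ gives $M\ge1/(4\pi J\omega)$. On some interval of length $1/(2\pi J)$ we have $|g|\ge M/2$. There
\[
|1-\kappa|\le3/M+4\pi J\omega\le16\pi J\omega,
\]
so $|\sigma_k+2\Phi|\le CJ\omega$. Since $J^2\omega\le CQ^{-1/2}$, the mean value theorem gives a point $t_k$ with
\begin{equation}\label{eq_crit}
|\sigma_k+2\Phi(t_k)|+|\Phi'(t_k)|\le CQ^{-1/2}.
\end{equation}

So every such $\sigma_k$ is nearly a critical value of $-2\Phi$. There are too many of them for this. Let $\delta=X^{-1/10}$. By \eqref{eq_osc} and Proposition \ref{prop_freq}(e), we can choose at least $X^{-o(1)}\delta^{-1}$ of these $\sigma_k$ that are $\delta$-separated. By \eqref{eq_crit}, Taylor's formula and $|\Phi''|\le1$, the corresponding points $t_k\in\T$ are $\frac12\delta^{1/2}$-separated. So there are at most $2\delta^{-1/2}$ of them, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_hess}]
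Take $k,n$ from Lemma \ref{lem_cross}, and let $\pm$ be the sign of $n$. Put
\[
k'=\pm l'-nl-k,\qquad w=e_kf^{-2},\qquad w'=e_{k'}(f^*)^{-2}.
\]
By Proposition \ref{prop_freq}(a), $|k'|\le2X+X|l|\le X^{3/2}$. By Cauchy's estimate, $c\le|f|\le C$ on the strip of width $ch$. We treat the three terms of \eqref{eq_H} separately.

The first term is $e_{k+k'}g_k$. Its frequencies lie in $\pm l'+\Z l$, which meets $\Z l'$ only at $\pm l'$. So its image under $\Lambda_x$ has modulus $2\pi|\hat g_k(n)|\ge2\pi X^{-2}$.

The third term is $-e_{k+k'}$. It is annihilated by $\Lambda_x$, because $|k+k'|<|l'|$.

For the second term, put $a=(f/f^*)^2$ and $\sigma'=2\rho+k'\cdot\alpha$. Modulo $1$,
\[
\sigma'=4\rho-\sigma_k-n\omega\pm\omega_{j+1}=4\rot+O(R^{-100}).
\]
Our point lies in $\mathcal N_{j-1}$, so $\norm{\sigma'+m\cdot\alpha}_\T\ge R^{-18}$ for $m\in\Z^2$, $|m|\le R^5$. Since $\norm{e(2\Phi)-1}_h\le CR^{-100}$, a Neumann series gives a trigonometric polynomial $u$ with $\norm u_{ch}\le R^{30}$ and
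\[
u-e(\sigma')u^+=\Pi_{R^5}\big[a+e(\sigma')(e(2\Phi)-1)u^+\big].
\]
By \eqref{eq_tail}, $u-e(\sigma'+2\Phi)u^+=a+O(\exp(-R))$ on $\T^2$. Equivalently,
\[
w'F^2=\mathcal L\big(e_{k'}e(2\Psi)u\big)+O(\exp(-R)).
\]
Apply $S$, use $S\mathcal L=\Pi_N$, and drop $\Pi_N$ by \eqref{eq_tail} as before. After multiplication by $wF^{*2}$ the rapidly oscillating factor $e(2\Psi)$ cancels:
\[
wF^{*2}S(w'F^2)=e_{k+k'}\,u/a+O(Q^{29}\exp(-R)).
\]
Here $\Lambda_x$ sees only Fourier coefficients of $u/a$ of order at least $|l'|-X^2\ge Q^{1/5}$, while $\norm{u/a}_{ch}\le CR^{30}$. So the second term contributes $o(X^{-2})$.

Altogether $|\Lambda_x(\mathcal H(w,w'))|\ge6X^{-2}$. The bilinear form $\Lambda_x\circ\mathcal H$ has norm at most $CQ^{40}$ with respect to $\norm\cdot_0$. Truncating $w$ and $w'$ to degree $X^2$ changes them by at most $\exp(-X)$, so the value remains at least $X^{-2}$. Each truncation is a combination of at most $5X^4$ functions $\tau_\nu$, with bounded complex coefficients. The claim follows.
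\end{proof}

\section{Proof of Proposition \ref{prop_step}}\label{sec_step}

Let $j\ge0$, and write $Q=Q_j$, $X=X_j$, $s=s_j$. Outside $\mathcal N_j$, the rotation number lies in one of at most $CQ^{10}$ intervals of length $CQ^{-18}$. Lemma \ref{lem_rot}, applied with the frames $W^\flat$, gives $\mm(G_j\setminus\mathcal N_j)\le CQ^{-8}$.

Now fix $E$ and the coefficients $t_k$ with $|k|>X^2$. For $|k|\le X^2$, use \eqref{eq_ak} to cut $[-a_k,a_k]$ into intervals of length between $s$ and $2s$. This divides the remaining parameters into boxes. Every box that meets $G_j$ lies in the set $\{|E-v(0)|\le3b^2\}$, which has $\mm$-measure $6b^2$. So it suffices to prove the following: \emph{if a box meets $G_j\cap\mathcal N_j$, then all but a fraction $1/X$ of its points have a modulated normal form of level $j+1$.}

Let $v$ be a point of the box with $(E,v)\in G_j\cap\mathcal N_j$. Fix a normal form of level $j$ for it, modulated if $j\ge1$, and let $F$ be the upper left entry of $W^\flat$. The points of the box are $v+w$, where $w=\sum_{|k|\le X^2}u_k\tau_k$ and $|u_k|\le2s$. For the potential $v+w$,
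\[
A[W^\flat]=D_\rho(I+P_w),\qquad P_w=P_0+(I+P_0)wY_F .
\]
On the strip of width $2h_{j+1}$ we have $\norm{P_0}\le Q^{-200}$ and $\norm w\le CX^4s$. So Sec.~\ref{sec_kam} gives a normal form of level $j+1$ at every point of the box. Denote its trigonometric polynomial by $\Phi_w$.

Fix $x\in\T$ and put $\Gamma(u)=\Lambda_x(\chi(P_w))$. By \eqref{eq_Phiprime},
\begin{equation}\label{eq_bad}
|\Phi_w'(x)|<\lambda_{j+1}\quad\Longrightarrow\quad|\Gamma(u)|<2\lambda_{j+1}\le s^3 .
\end{equation}
We claim that $|\Gamma|<s^3$ on at most a fraction $s^{1/5}$ of the box. By Cauchy's estimates, the derivatives of $\chi$ of order $n\le3$ are $O(Q^{30n})$ on the ball $\norm P\le2Q^{-200}$.

Let $j\ge1$. On the box, $\Gamma=\Gamma_2+O(s^{3-o(1)})$, where $\Gamma_2$ is the Taylor polynomial of degree two at $u=0$. For $\nu,\nu'$ as in Proposition \ref{prop_hess},
\[
\partial_{u_\nu}\partial_{u_{\nu'}}\Gamma(0)=-(2\pi i)^{-1}\Lambda_x(\mathcal H(\tau_\nu,\tau_{\nu'}))+O(Q^{11+90-200}),
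\]
which has modulus at least $cX^{-11}$. Consider the coordinate directions of $u_\nu$ and $u_{\nu'}$, and their sum. For one of these three, the restriction of $\Gamma_2$ to every line in that direction is a quadratic polynomial whose leading coefficient has modulus at least $X^{-12}$. On such a line, $|\Gamma_2|\le s^{5/2}$ is possible only within $X^6s^{5/4}$ of the real part of one of the two roots. By Fubini's theorem, this happens on a fraction at most $CX^6s^{1/4}\le s^{1/5}$ of the box.

For $j=0$ the first variation suffices. Here $F=f$. Throughout the box, \eqref{eq_taylor} gives
\[
\partial_{u_\nu}\Gamma=(2\pi)^{-1}\Lambda_x(\tau_\nu ff^*)+o(1).
\]
Since $\norm f_{1/b}\le b$ and $|l_1|=X_0$, we have $\Lambda_x(e_{l_1}ff^*)=2\pi i\,e(x)\int|f|^2+o(1)$. So for one of $\nu=\pm l_1$, the derivative $\partial_{u_\nu}\Gamma$ stays within $o(1)$ of a constant of modulus at least $c$. Hence $|\Gamma|<s^3$ on a fraction at most $Cs^2$ of the box. The claim is proved.

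Now integrate over $x$. By \eqref{eq_bad}, the measure of $\{x:|\Phi_w'(x)|<\lambda_{j+1}\}$ has average at most $s^{1/5}$ over the box. It therefore exceeds $1/X$ on at most a fraction $Xs^{1/5}\le1/X$ of the box. At all other points the new normal form is modulated. \qed

\section{Proof of Theorems \ref{thm_main} and \ref{thm_general}}\label{sec_proof}

\begin{proof}[Proof of Proposition \ref{prop_limit}]
Fix $(E,v)\in G_\infty$.

(i) The point lies in every $\mathcal N_j$. Starting from level $0$, repeated use of Sec.~\ref{sec_kam} gives normal forms with frames $W_{j+1}=W_j^\flat U_j$. We do not need these to be modulated. Write $W_j=B_jZ$ and $\mathsf M_j=B_jB_j^T$. Passing from $W_j$ to $W_j^\flat$ multiplies $B_j$ on the right by a rotation and does not change $\mathsf M_j$. So by \eqref{eq_flat} and Lemma \ref{lem_kam},
\[
\norm{\mathsf M_{j+1}-\mathsf M_j}_{h_{j+1}}\le CQ_j^{29}\exp(-Q_{j-1})\qquad(j\ge1).
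\]
This decays faster than any power of $h_{j+1}$, so $\mathsf M_j\to\mathsf M$ in $C^\infty(\T^2)$. The limit is positive definite, has determinant $1$, and satisfies $A\mathsf MA^T=\mathsf M^+$. Thus $B_\infty=\mathsf M^{1/2}$ conjugates $A$ into $SO(2)$.

For the remaining parts, take a modulated normal form of level $j$, with the abbreviations of Sec.~\ref{sec_second} and $\lambda=\lambda_j$. Put
\[
n=\lfloor\lambda Q/16\rfloor=Q^{1-o(1)},\qquad\Phi_n(x)=\sum_{m=0}^{n-1}\Phi(x+m\omega).
\]
On $\T^2$, the functions $W$ and $W^{-1}$ have Lipschitz constant $CR^3=n^{o(1)}$, and
\begin{equation}\label{eq_An}
A_n(\theta)=W(\theta+n\alpha)D_{n\rho+\Phi_n(l\cdot\theta)}W(\theta)^{-1}+o(1).
\end{equation}
Call $x$ good if $|\Phi'(x)|\ge\lambda$. Since $|\Phi''|\le1$ and $n\omega\le\lambda/4$, a good $x$ satisfies
\begin{equation}\label{eq_fast}
|\Phi_n'(x+t)|\ge n\lambda/2,\qquad|\Phi_n''(x+t)|\le n\qquad(|t|\le\lambda/4).
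\end{equation}
Fix $\xi\in\R^2$ with $l\cdot\xi=1$ and $|\xi|\le1$.

(ii) Suppose that $E$ is subcritical. By Proposition \ref{prop_growth}, $\log\norm{A_n}\le Cn^{1-c}$ on a fixed strip. By (i), $\norm{A_n}_0\le C$. The three lines theorem shows that $A_n$ is uniformly bounded on a strip of width $cn^{c-1}$. So $A_n$ has Lipschitz constant at most $Cn^{1-c}$ on $\T^2$.

On the other hand, let $x=l\cdot\theta$ be good. By \eqref{eq_fast} there is $0<t\le1/(n\lambda)$ with $|\Phi_n(x+t)-\Phi_n(x)|=\frac12$. By \eqref{eq_An}, $A_n(\theta+t\xi)=-A_n(\theta)+o(1)$. Since $\norm{A_n(\theta)}\ge1$, the Lipschitz constant is at least $n\lambda=n^{1-o(1)}$. This is a contradiction for large $j$.

(iii) Let $u$ be a Bloch wave. By (i), $|B_\infty^{-1}u|=|z|\,|B_\infty^{-1}u|^+$. Recurrence gives $|z|=1$, and ergodicity shows that $|B_\infty^{-1}u|$ is constant. So $\tilde u=W^{-1}u$ is bounded above and away from zero, uniformly in $j$. Translation is continuous on $L^2$, and $W^{-1}$ is $n^{o(1)}$-Lipschitz. Hence $\norm{\tilde u(\cdot+t\xi)-\tilde u}_{L^2}\to0$ as $j\to\infty$, uniformly for $0\le t\le n^{-1/2}$. For these $t$, \eqref{eq_An} at the point $\theta+t\xi$ gives
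\[
D_{n\rho+\Phi_n(l\cdot\theta+t)}\,\tilde u(\theta)=z^n\tilde u(\theta+n\alpha)+o(1)\qquad\text{in }L^2(\T^2).
\]
Average over $t\in[0,n^{-1/2}]$. If $l\cdot\theta$ is good, then \eqref{eq_fast} and integration by parts show that the average of the diagonal matrix is $O(n^{-1/2}\lambda^{-2})=o(1)$. The other $\theta$ have measure $o(1)$. So the left side tends to $0$ in $L^2$ while the right side does not, a contradiction.

(iv) Let $\beta=p_j/q_j$, $q=q_j$ and $W=BZ$. By Proposition \ref{prop_freq}(d),
\[
W(\theta+\beta)^{-1}A(\theta)W(\theta)=D_{\rho+\Phi(l\cdot\theta)}+O(R^3Q^{-1/2}),
\]
and $l\cdot\theta$ is constant modulo $1$ along $\beta$-orbits. So the monodromy matrix of $H_{\beta,\theta}$ is
\[
\mathcal A(\theta)=B(\theta)\,\mathsf R_{q\rho+q\Phi(l\cdot\theta)}\,B(\theta)^{-1}+o(1).
\]
By \eqref{eq_osc}, $q\osc\Phi>1$. So the angle takes both of the values $\pm\frac14$ modulo $1$, and there
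\[
\mathcal A_{21}-\mathcal A_{12}=\pm\operatorname{tr}(BB^T)+o(1).
\]
By continuity, $\mathcal A(\theta)$ is symmetric for some $\theta$. A symmetric matrix in $SL(2,\R)$ is hyperbolic or equal to $\pm I$. By Lemma \ref{lem_closed}, the second case occurs only on an $\mm$-null set. In the first case $E\notin\sigma(H_{\beta,\theta})$, so $E\notin S_-(\beta)$.
\end{proof}

Proposition \ref{prop_step} gives
\begin{equation}\label{eq_total}
\mm(G_0\setminus G_\infty)\le C(b)/X_0 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Let $\epsilon<1$ and $I=[-2+\epsilon/4,\,2-\epsilon/4]$. For $E\in I$ and $v=0$, a constant frame of norm at most $b=b(\epsilon)$ brings $A$ to the form $D_\rho$. Take any $\alpha_0$, and let
\[
v_0=0,\qquad a_k=Q_0^{-300}\exp(-|k|^{10/9}).
\]
For large $X_0$, condition \eqref{eq_ak} holds. Every $v\in\operatorname{supp}\mu$ is entire, with $\norm v_1\le CQ_0^{-300}$. Hence $G_0\supset I\times\operatorname{supp}\mu$. Choose $X_0$ so that the right side of \eqref{eq_total} is less than $\epsilon^2/2$. By Proposition \ref{prop_limit} and Fubini's theorem, with probability greater than $1-\epsilon$ the properties (i)--(iv) hold on a set of energies of measure greater than $4-\epsilon$.
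\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_general}]
Multiplying a conjugacy by $\mathsf R_{k\cdot\theta}$, we may assume that it is null-homotopic. So $\mathcal R$ is the increasing union, over large $b$, of the closed sets $\mathcal R_b$ on which
\[
W(\cdot+\alpha_0)^{-1}AW=D_\rho\quad\text{for some $\rho$ and some frame with }\norm W_{4/b}\le b/2 .
\]
As $\mm(\mathcal R)<\infty$, we can fix $b$ with $\mm(\mathcal R\setminus\mathcal R_b)<\epsilon/3$. Apply Lemma \ref{lem_rot} at the frequency $\alpha_0$, with $\varepsilon=0$. It gives $\kappa>0$ such that, outside a further set of measure $\epsilon/3$,
\[
\norm{2\rho+k\cdot\alpha_0}_\T\ge\kappa(1+|k|)^{-3}\qquad\text{for all }k\in\Z^2 .
\]
We show that the remaining points lie in $G_0$ if $X_0$ is large. Together with \eqref{eq_total} and Proposition \ref{prop_limit}, this proves the theorem.

Let $\norm{k\cdot\alpha_0}_\T\ge c|k|^{-\tau}$ for $k\ne0$, where $\tau\ge3$. Since $|\alpha-\alpha_0|\le C/X_0$, at the frequency $\alpha$ we have $A[W]=D_\rho(I+P)$ with $\norm P_{2/b}\le C/X_0$. Apply Lemma \ref{lem_kam} with
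\[
h=2/b,\qquad N=X_0^{1/(2\tau+6)},\qquad\gamma=N^{-\tau-1},\qquad l=l_1 .
\]
For large $X_0$, condition \eqref{eq_nonres} holds, and $K=5X_0^{1/2}$. Since $|l_1|>N$, we get $\Phi=0$. The error is at most $C\exp(-2N/b)\le Q_0^{-200}$. So $(WU,\rho')$ is a normal form of level $0$.
\end{proof}

\begin{remark}\label{rem_final}
(1) Let $B_\infty$ conjugate $A$ to $\mathsf R_\varphi$, as in (i). Then $B_\infty+iy\cdot\nabla B_\infty$ conjugates $A(\cdot+iy)$ to $\mathsf R_{\varphi+iy\cdot\nabla\varphi}+O(|y|^2)$. Hence $L(E,y)\le C|y|\norm{\nabla\varphi_n}_0/n+C_n|y|^2$ for every $n$, where $\varphi_n$ is the Birkhoff sum of $\varphi$. By unique ergodicity, $L(E,y)=o(|y|)$ on $G_\infty$.

(2) By Dirichlet's theorem there are $\tilde q_j\le Q_j^{10}$ and $\tilde p_j$ with $|\tilde q_j\alpha-\tilde p_j|\le CQ_j^{-5}$. On $G_j$, \eqref{eq_flat} shows that the $\tilde q_j$-step transfer matrix at the frequency $\tilde p_j/\tilde q_j$ has trace $2\cos(2\pi\tilde q_j\rot)+O(Q_j^{-2})$ for all $\theta$. So $E\in S_-(\tilde p_j/\tilde q_j)$ unless $\norm{2\tilde q_j\rot}_\T<Q_j^{-1/2}$. By Lemma \ref{lem_rot}, this excludes energies of measure $O(Q_j^{-1/2})$. By the Borel--Cantelli lemma, almost every $E\in\mathcal C$ eventually lies in $S_-(\tilde p_j/\tilde q_j)$.
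\end{remark}

\appendix

\section{Sublinear growth at subcritical energies}\label{app_growth}

\begin{prop}\label{prop_growth}
Let $\alpha$ satisfy \eqref{eq_arith} and let $E$ be subcritical. Then there are $h,c,C>0$ such that $\log\norm{A_n}_h\le Cn^{1-c}$ for all $n\ge1$.
\end{prop}

We use two standard facts. First, let $0\le u\le M$ be $1$-periodic and subharmonic on $|\im z|<\varrho\le1$. Its Riesz mass in the half strip is at most $CM/\varrho$, and its Fourier coefficients on $\R$ satisfy (see \cite[Ch.~4]{B3})
\begin{equation}\label{eq_fourier}
|\hat u(k)|\le CM/(\varrho|k|).
\end{equation}
The second is the avalanche principle \cite{GS1,GS2}, for four factors. Let $M_1,\dots,M_4\in SL(2,\C)$ have norms at least $\varkappa>4$, and suppose that $\norm{M_{i+1}}\norm{M_i}<\varkappa^{1/2}\norm{M_{i+1}M_i}$ for $i=1,2,3$. Then
\begin{equation}\label{eq_ap}
\Big|\log\norm{M_4M_3M_2M_1}+\log\norm{M_2}+\log\norm{M_3}-\sum_{i=1}^3\log\norm{M_{i+1}M_i}\Big|\le C .
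\end{equation}

\begin{proof}
Choose $h_*\le\frac12$ so that $A$ is bounded on the strip of width $h_*$ and $L(E,y)=0$ for $|y|_\infty<h_*$. Put $u_n=\log\norm{A_n}\ge0$ and
\[
\ell_n(y)=\int_{\T^2}u_n(\theta+iy)\,\ud\theta,\qquad r(y)=h_*-|y|_\infty,\qquad\Gamma_n=\max_{|y|_\infty<h_*}\exp(-1/r(y))\,\ell_n(y).
\]
Both $\ell_n$ and $\Gamma_n$ are subadditive in $n$. We claim that for large $n$,
\begin{equation}\label{eq_doubling}
\Gamma_{2n}\le\max\{1.99\,\Gamma_n,\ 2n^{1/2}\}.
\end{equation}
This gives $\Gamma_n\le Cn^{1-c}$, first for powers of $2$ and then, by subadditivity, for all $n$. The proposition then follows with $h=h_*/4$, by the sub-mean value inequality for the plurisubharmonic function $u_n$.

Suppose that \eqref{eq_doubling} fails for a large $n$. Fix $y$ at which $\Gamma_{2n}$ is attained, and write $r=r(y)$ and $\ell_m=\ell_m(y)$. Then
\[
\ell_{2n}>1.99\,\ell_n,\qquad\ell_n\ge n^{1/2},\qquad r\ge1/\log n,
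\]
the last because $\ell_{2n}\le Cn$. For $|y'-y|_\infty\le r^2/2$ the weights at $y'$ and $y$ are comparable. Since $\Gamma_n\le\Gamma_{2n}$, it follows that $\ell_n(y')\le C\ell_n$. By the sub-mean value inequality, $u_n\le Cr^{-4}\ell_n$ for $|\im\theta-y|_\infty\le r^2/4$.

Let $m=2^in$ and $T_i=2^i\ell_n\ge m^{1/2}$. By subadditivity, $u_m\le Cr^{-4}T_i$ on the same region. We estimate the variance of $u_m(\cdot+iy)$ on $\T^2$. Let $K=(\log m)^{16}$. By \eqref{eq_fourier} in each variable, the modes with $|k|>K$ contribute at most $Cr^{-12}T_i^2/K$. Since $|u_m^+-u_m|\le C$, every other nonzero mode has a coefficient of modulus at most $C/\norm{k\cdot\alpha}_\T$, which is $m^{o(1)}$ by \eqref{eq_arith}. Hence
\begin{equation}\label{eq_var}
\norm{u_m(\cdot+iy)-\ell_m}_{L^2}\le C(\log m)^{-2}T_i .
\end{equation}

Put $x_i=\ell_m/T_i$ and $d_i=(2\ell_m-\ell_{2m})/T_i\ge0$. Then $x_0=1$, $d_0\le0.01$ and $x_{i+1}=x_i-d_i/2$. Suppose that $x_i\ge\frac12$ and $d_i\le0.1$. Split $A_{4m}(\theta+iy)$ into four blocks of length $m$. By \eqref{eq_var}, outside a set of $\theta$ of measure $C(\log m)^{-4}$, the logarithmic norms of the four blocks and of the three adjacent pairs are all within $T_i/100$ of their means. There \eqref{eq_ap} applies, with $\varkappa=\exp(0.49\,T_i)$. Integrate it, and use the Cauchy--Schwarz inequality and \eqref{eq_var} on the exceptional set. This gives
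\[
|\ell_{4m}+2\ell_m-3\ell_{2m}|\le C(\log m)^{-2}T_i,\qquad\text{so}\qquad d_{i+1}\le d_i/2+C(\log m)^{-2}.
\]
The errors add up to $O(1/\log n)$. By induction, $\sum_id_i\le0.1$ and $x_i\ge\frac12$ for all $i$. Therefore $L(E,y)\ge\ell_n/(2n)>0$, a contradiction.
\end{proof}

\section{Closed gaps are exceptional}

\begin{lemma}\label{lem_closed}
Let $\beta\in\T^2$ have order $q\ge3$, let $E\in\R$, and let $\mu$ be admissible. For $\mu$-almost every $v$, the monodromy matrix of $H_{\beta,\theta}$ at $E$ differs from $\pm I$ for all $\theta\in\T^2$.
\end{lemma}

\begin{proof}
Regard the monodromy $\mathcal A$ as a function of the $q$-periodic potential $V\in\R^q$, and let $\mathcal V=\{V:\mathcal A(V)=\pm I\}$. The matrix $\mathcal A^{-1}\partial\mathcal A/\partial V_n$ is nilpotent and nonzero. Its kernel is the line of initial data of the solutions that vanish at $n$. On $\mathcal V$ these lines are $q$-periodic in $n$. If $V_n\neq E$, the lines for $n-1$, $n$ and $n+1$ are distinct, so the three nilpotent matrices span $\mathfrak{sl}(2,\R)$. Thus $\mathcal V$ is a submanifold of codimension $3$, apart from possibly the point $(E,\dots,E)$.

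Fix the coefficients $t_k$ with $|k|>2q$. The map $((t_k)_{|k|\le2q},\theta)\mapsto(v(\theta+n\beta))_{0\le n<q}$ is a submersion, because trigonometric polynomials of degree $2q$ interpolate arbitrary data on a $\beta$-orbit. So the preimage of $\mathcal V$ has codimension at least $3$. Its projection along the two variables $\theta$ has measure zero.
\end{proof}

\end{document}
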